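# Two-term Weyl asymptotics for the Steklov problem on polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Girouard, Lagacé, Polterovich and Savo conjectured that the Steklov counting function of any polyhedron in $\mathbb R^d$, $d\ge3$, has a two-term asymptotic expansion whose second coefficient is governed by the dihedral angles. We prove this with an explicit coefficient in every dimension and with remainder $O(\sigma^{d-2}/\log\sigma)$. No convexity, arithmetic or dynamical assumption is needed. Neumann and Dirichlet walls are allowed, which also settles a conjecture of Mayrand, Senécal and St-Amant on sloshing.

## 1. Introduction

Let $d\ge 3$, $n=d-1$, $m=d-2$, and let $\kappa_j$ be the volume of the unit ball in $\mathbb R^j$.

A *polyhedron* is a connected open set $\Omega\subset\mathbb R^d$ which is the interior of a finite union of closed $d$-simplices meeting face to face. The simplices of dimension $d-1$ and $d-2$ in $\partial\Omega$ are its *facets* and *ridges*. We require each ridge $e$ to lie in exactly two facets, so that it has an interior dihedral angle $\theta_e\in(0,2\pi)$. This class contains all Lipschitz polyhedra, and in particular all convex polytopes.

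Give each facet a type: Steklov (S), Neumann (N) or Dirichlet (D). Let $\Gamma\ne\emptyset$ be the union of the Steklov facets. We write $N(\sigma)$ for the number of eigenvalues $\sigma_j<\sigma$ of
$$\Delta u=0\ \text{ in }\Omega,\qquad \partial_{\mathbf n}u=\sigma_j u\ \text{ on }\Gamma,$$
with the homogeneous Neumann or Dirichlet condition on the other facets. The Steklov problem is the case $\Gamma=\partial\Omega$. The sloshing problem has Neumann walls.

### Previous results

The leading term of $N$ is known for the Steklov problem on all Lipschitz domains (Rozenblum [R]). For domains with edges in dimension $d\ge3$, the best results on the second term are the following.

* Girouard, Lagacé, Polterovich and Savo [GLPS] proved a two-term formula for cuboids, by separation of variables. They conjectured that a two-term formula holds for any polyhedron in dimension $d\ge3$, with coefficients depending on the dimension and the dihedral angles.
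* Ivrii [I] obtained the remainder $O(\sigma^{d-2})$ for manifolds with edges. His two-term formula requires a non-periodicity hypothesis and that all dihedral angles exceed $\pi$.
* Mayrand, Senécal and St-Amant [MSS] studied sloshing in triangular prisms with wall angles of the form $\pi/(2q)$. They proved a two-term formula when both angles are $\pi/4$. For the other angles they proved a lower bound and conjectured equality.
* Park [P] recently proved a two-term formula with remainder $o(\sigma)$ for the regular tetrahedron in $\mathbb R^3$. He also computed the coefficient $I(\theta)/\pi$ below for convex three-dimensional wedges.

### The new result

Put
$$\gamma_m(\nu)=\frac1\pi\int_0^\infty\frac{\cos 2\nu\tau}{\cosh^m\tau}\,d\tau .$$
Thus $\gamma_1=\frac1{2\cosh\pi\nu}$, $\gamma_2=\frac{\nu}{\sinh\pi\nu}$, $\gamma_{m+2}=\frac{m^2+4\nu^2}{m(m+1)}\gamma_m$, and $\int_0^\infty\gamma_m\,d\nu=\frac14$. Define
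$$Z_D(\alpha)=-\int_0^\infty\frac{\tanh(\pi\nu/2)}{\tanh\alpha\nu}\,\gamma_m\,d\nu,\qquad Z_N(\alpha)=Z_D(\alpha)+2\int_0^\infty\frac{\sinh\pi\nu}{\sinh2\alpha\nu}\,\gamma_m\,d\nu,$$
$$Z_S(\theta)=Z_N(\theta/2)+Z_D(\theta/2).$$
We have $Z_N(\pi/2)=\frac14$ and $Z_D(\pi/2)=-\frac14$, so $Z_S(\pi)=0$. For a ridge $e$ of a Steklov facet, let $Z_e$ be $Z_S(\theta_e)$, $Z_N(\theta_e)$ or $Z_D(\theta_e)$, according to the type of the other facet containing $e$.

**Theorem.** *For every polyhedron $\Omega\subset\mathbb R^d$, $d\ge3$, as $\sigma\to\infty$,*
$$N(\sigma)=\frac{\kappa_{d-1}|\Gamma|}{(2\pi)^{d-1}}\,\sigma^{d-1}+\frac{\kappa_{d-2}}{(2\pi)^{d-2}}\Big(\sum_{e\subset\Gamma}|e|\,Z_e\Big)\sigma^{d-2}+O\Big(\frac{\sigma^{d-2}}{\log\sigma}\Big).$$

For cuboids, [GLPS] obtain a power-saving remainder. We do not claim one in general.

For $d=3$ the coefficients simplify. Let $I(\theta)=\int_0^\infty(\tanh\pi\nu\,\coth\theta\nu-1)\,d\nu$. The identities $\tanh\frac x2/\cosh x=\tanh x-\tanh\frac x2$ and $1/\sinh 2x=\coth x-\coth2x$ give
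$$Z_N(\alpha)=\tfrac12I(\alpha),\qquad Z_D(\alpha)=I(2\alpha)-\tfrac12I(\alpha),\qquad Z_S(\theta)=I(\theta).\tag{1}$$
So the Steklov problem on any polyhedron in $\mathbb R^3$ satisfies
$$N(\sigma)=\frac{|\partial\Omega|}{4\pi}\sigma^2+\frac\sigma\pi\sum_e|e|\,I(\theta_e)+O(\sigma/\log\sigma).$$

### Method

$N(\sigma)$ is the number of negative eigenvalues of the Robin Laplacian with parameter $\sigma$. We use the idea of Khalile's treatment [K] of that operator on polygons: cut out the singular set by a partition of unity, replace the pieces by model operators, and build quasimodes from Robin solutions on infinite sectors.

Localisation gives the Riesz mean with a nearly optimal error (Section 3). As a result, only a *lower* bound on the fine-scale density of eigenvalues is needed (Section 7). For a lower bound we may discard all waves that approach a vertex or graze a ridge (Section 6). Sections 4 and 5 solve the sector problem and compute the coefficient.

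Below, $c,C>0$ denote constants depending only on the geometry and on fixed auxiliary functions. We fix smooth $\chi,\tilde\chi\ge0$ on $[0,\infty)$ with $\chi^2+\tilde\chi^2=1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

## 2. The operators and a pointwise bound

Call $u\in H^1(\Omega)$ *admissible* if it vanishes on the Dirichlet facets. Let $Ef$ be the admissible function of least Dirichlet integral with trace $f$ on $\Gamma$. The closed form $q[f]=\|\nabla Ef\|^2$ defines the Dirichlet-to-Neumann operator $D\ge0$ on $L^2(\Gamma)$, whose eigenvalues are the $\sigma_j$. For admissible $u$,
$$q(u|_\Gamma,f)=\langle\nabla u,\nabla Ef\rangle.\tag{2}$$
The Sobolev, trace and compactness theorems hold in $\Omega$, because they hold on each simplex.

The *model* of a Steklov facet $F$ is the tangent half-space. The model of a ridge $e\subset\Gamma$ is the tangent wedge, with the same types on its two sides. We define $D_F,E_F,D_e,E_e$ in the same way, using functions $u\in L^{2d/(d-2)}$ with $\nabla u\in L^2$.

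Near $F$ we use coordinates $(x',z)$, where $z$ is the depth. Near $e$ we use $(y,X)\in\mathbb R^m\times\mathbb R^2$, with $y$ along $e$. On a Steklov side, $s$ denotes the distance to the ridge.

**Lemma 1.** *In $\Omega$ or in a model, let $(g_l)$ be an orthonormal basis of the range of $1_{[0,\lambda)}(D)$, $\lambda\ge1$. Then $\sum_l|g_l|^2\le C\lambda^n$ a.e. on $\Gamma$, and*
$$\sum_l|Eg_l(x)|^2\le C\lambda^n\big(1+\lambda\operatorname{dist}(x,\Gamma)\big)^{-1}.$$
*In particular $N(\lambda)\le C\lambda^n$.*

*Proof.* It suffices to prove these bounds for $|f|^2$ and $|Ef|^2$, where $f$ is any unit vector in the range.

Contractions do not increase the Dirichlet integral, so $q$ is a Dirichlet form. The trace inequality gives $\|f\|^2_{2n/(n-1)}\le C(q[f]+\|f\|_2^2)$. For a Dirichlet form this implies $\|e^{-tD}\|_{2\to\infty}\le Ct^{-n/2}$ for $0<t\le1$ [D, §2.4]. Taking $t=1/\lambda$ gives $\|f\|_\infty^2\le C\lambda^n$. Truncation shows that $\|Ef\|_\infty\le\|f\|_\infty$.

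Now let $t=\operatorname{dist}(x,\Gamma)$. In the ball $B(x,t)$, the function $Ef$ is harmonic with homogeneous conditions on any walls. Moser's local boundedness estimate, which uses only the Caccioppoli and Sobolev inequalities, gives
$$|Ef(x)|^2\le Ct^{2-d}\|Ef\|^2_{2d/(d-2)}\le C\lambda t^{2-d}=C\lambda^n(\lambda t)^{1-n}.$$
Since $n\ge2$, the lemma follows. ∎

## 3. The Riesz mean

Let $\mathcal R(\lambda)=\operatorname{tr}(\lambda-D)_+=\int_0^\lambda N$.

For the half-space, the diagonal of $(\lambda-D_F)_+$ is $R_\infty\lambda^{n+1}$, with $R_\infty=\kappa_n/((n+1)(2\pi)^n)$. By translation and dilation invariance, the diagonal of $(\lambda-D_e)_+$ has the form $\lambda^{n+1}R_e(\lambda s)$. The function $R_e$ is bounded, by Lemma 1. Summing over the one or two Steklov sides of the wedge, put
$$G_e(L)=\sum_{\rm sides}\int_0^\infty\chi(s/L)^2\,(R_e(s)-R_\infty)\,ds .$$
Clearly $|G_e(L)|\le CL$.

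**Proposition 2.** *The limit $b_e=\lim_{L\to\infty}G_e(L)$ exists, and*
$$\mathcal R(\lambda)=R_\infty|\Gamma|\lambda^{n+1}+\lambda^n\sum_e|e|\,b_e+O(\lambda^{n-1}\log^2\lambda).$$

*Proof.* We use a multiscale localisation, as in [FG] for the Laplacian.

**The partition.** Let $K$ be the union of the ridges in $\Gamma$, and $K'$ the union of their boundaries. Put $r=\operatorname{dist}(\cdot,K')$, $d_e=\operatorname{dist}(\cdot,\partial e)$ and $d_F=\operatorname{dist}(\cdot,\partial F)$. Fix a small $c_1>0$ such that:

* the tubes $\{y\in e,\ |X|<3c_1d_e(y)\}$ are disjoint;
* the collars $\{x'\in F,\ 0\le z<3c_1d_F(x')\}$ are disjoint;
* in each tube or collar, $\Omega$ coincides with the corresponding model.

Choose $L_e\in[1,\infty]$ for each ridge. Let $L=\min L_e$ and $\rho_e(y)=\min(c_1d_e(y),L_e/\lambda)$. Define
$$\chi_0=\chi(\lambda r),\qquad\chi_e=\tilde\chi(\lambda r)\,\chi\Big(\frac{|X|}{\rho_e}\Big),\qquad \chi_F=\tilde\chi(\lambda r)\prod_e\tilde\chi\Big(\frac{|X|}{\rho_e}\Big)\cdot\chi\Big(\frac z{c_1d_F}\Big).$$
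Outside their tubes or collars, the factors $\chi$ are extended by $0$ and the factors $\tilde\chi$ by $1$. Let $\chi_*$ be the product of all the factors $\tilde\chi$, including $\prod_F\tilde\chi(z/(c_1d_F))$. The squares of these Lipschitz functions sum to $1$, and $\chi_*=0$ on $\Gamma$.

Where a tube factor varies, $\rho_e\ge c(\operatorname{dist}(x,K)+\min(r,L/\lambda))$. Where a collar factor varies, $d_F\ge c\operatorname{dist}(x,K)$. Moreover $\operatorname{dist}(x,K)\ge c\min(r,L/\lambda)$ on the support of $\prod_e\tilde\chi(|X|/\rho_e)$. Hence
$$W:=\sum_j|\nabla\chi_j|^2\le\frac C{(\lambda^{-1}+r)^2}+\frac C{(L/\lambda+\operatorname{dist}(x,K))^2}.$$

Let $t(x)$ be the distance to the union of the hyperplanes of the Steklov facets. The integral of $(1+\lambda t)^{-1}$ over a ball of radius $R$ is at most $CR^n\lambda^{-1}\log(2+\lambda R)$. The sets $K$ and $K'$ are covered by $CR^{1-n}$ and $CR^{2-n}$ such balls, respectively. Dyadic summation gives
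$$\int_\Omega\frac{\lambda^n\,W}{1+\lambda t}\,dx\le C\mathcal E,\qquad \mathcal E=\lambda^{n-1}\log^2\lambda+\lambda^n\frac{\log 2L}{L}.\tag{3}$$
The last term is absent if $L=\infty$.

**Comparison with the models.** Let $\mathcal M=\sum_j\operatorname{tr}\chi_j(\lambda-D_j)_+\chi_j$, where $j$ runs over the ridges and facets in $\Gamma$.

Let $(f_l)$ be the orthonormal eigenfunctions of $D$ below $\lambda$, and $u_l=Ef_l$. The IMS formula gives
$$\mathcal R(\lambda)=\sum_{j,l}\big(\lambda\|\chi_jf_l\|^2-\|\nabla(\chi_ju_l)\|^2\big)+\int_\Omega W\sum_l|u_l|^2 .$$
For a ridge or facet $j$, the summand is at most $\langle(\lambda-D_j)_+\chi_jf_l,\chi_jf_l\rangle$. The terms with $\chi_*$ are nonpositive. Those with $\chi_0$ total at most $C\lambda^{n+1}\lambda^{-2}$, by Lemma 1. So Lemma 1 and (3) give $\mathcal R\le\mathcal M+C\mathcal E$.

Conversely, let $(g_{jl})_l$ be an orthonormal basis of the range of $\Pi_j=1_{[0,\lambda)}(D_j)$. Since $\sum_j\chi_j\Pi_j\chi_j\le1$ on $L^2(\Gamma)$,
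$$\mathcal R(\lambda)\ge\sum_{j,l}\big(\lambda\|\chi_jg_{jl}\|^2-\|\nabla(\chi_jE_jg_{jl})\|^2\big).$$
By (2),
$$\|\nabla(\chi_jE_jg)\|^2=\operatorname{Re}\langle D_jg,\chi_j^2g\rangle+\int|\nabla\chi_j|^2|E_jg|^2 .$$
Lemma 1 for the models and (3) now give $\mathcal R\ge\mathcal M-C\mathcal E$.

We evaluate $\mathcal M$ from the diagonals. The set $\Gamma\cap\{r\le2/\lambda\}$ contributes $O(\lambda^{n-1})$, so
$$\mathcal R(\lambda)=R_\infty|\Gamma|\lambda^{n+1}+\lambda^n\sum_e\int_eG_e(\lambda\rho_e(y))\,dy+O(\mathcal E),\tag{4}$$
uniformly in the $L_e$.

**Comparison of partitions.** For fixed finite $L_e$, the integral in (4) tends to $|e|G_e(L_e)$ as $\lambda\to\infty$. Subtract two copies of (4). In the first, all parameters equal $L$. In the second, a single $L_e$ is changed to $L'>L$. Dividing by $\lambda^n$ and letting $\lambda\to\infty$ gives
$$|G_e(L)-G_e(L')|\le CL^{-1}\log 2L .$$
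So $b_e$ exists, and $|G_e(u)-b_e|\le C\log(2+u)/(1+u)$ for all $u>0$. Now apply (4) with every $L_e=\infty$. ∎

## 4. Surface waves in a sector

Consider the sector $\{0<\phi<\alpha\}$ with $0<\alpha<2\pi$, and write $(s,z)=(r\cos\phi,r\sin\phi)$. Fix a wall type $\sharp\in\{N,D\}$. For $\tau>0$ let $k=\operatorname{sech}\tau$ and $p=\tanh\tau$. We solve
$$(\Delta-k^2)\Psi=0,\qquad\partial_{\mathbf n}\Psi=\Psi\ \text{ at }\phi=0,\qquad\text{condition }\sharp\text{ at }\phi=\alpha.\tag{5}$$
Put $\phi_0=\min(\alpha,1)/4$ and
$$\vartheta_D(\tau)=\frac12\int_0^\infty\Big(1-\frac{\tanh(\pi\nu/2)}{\tanh\alpha\nu}\Big)\frac{\sin2\nu\tau}{\nu}\,d\nu,\qquad \vartheta_N=\vartheta_D+\arg\cos\Big(\frac{\pi^2}{4\alpha}-\frac{i\pi\tau}{2\alpha}\Big).$$

**Lemma 3.** *Problem (5) has a weak solution $\Psi_\sharp$, in $H^1$ on bounded sets, with the following property. If $0<\delta\le\frac12$ and $k,p\ge\delta$, then $|\Psi_\sharp|\le\delta^{-C}$, and for $r\ge1$ the function*
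$$\Psi_\sharp-\chi(\phi/\phi_0)\,e^{-z}\sin(ps+\vartheta_\sharp)$$
*and its gradient are $O(\delta^{-C}e^{-c\delta r})$.*

The construction is the classical one of Sommerfeld and Malyuzhinets [M]; compare Peters [Pe]. We give the details because we need the uniform bounds.

*Proof.* **The amplitude.** For $-\pi/2<\operatorname{Re}\zeta<2\alpha+\pi/2$ define
$$M(\zeta)=\exp\int_0^\infty\frac{(\cosh\nu(\zeta-\alpha)-1)\cos\nu\tau}{\nu\cosh(\pi\nu/2)\sinh\alpha\nu}\,d\nu .$$
Then $M(2\alpha-\zeta)=M(\zeta)$. For $|\operatorname{Re}\zeta|<\pi/2$,
$$\log\frac{M(\zeta)}{M(-\zeta)}=-2\int_0^\infty\frac{\sinh\nu\zeta\,\cos\nu\tau}{\nu\cosh(\pi\nu/2)}\,d\nu=\log\frac{1-k\sin\zeta}{1+k\sin\zeta}.$$
The last equality follows by differentiation from $\int_0^\infty\cosh(b\nu)/\cosh(\pi\nu/2)\,d\nu=1/\cos b$. Hence
$$M(\zeta)=\frac{1-k\sin\zeta}{1+k\sin\zeta}\,M(\zeta+2\alpha).\tag{6}$$
This continues $M$ to the strip $-\frac\pi2-3\phi_0\le\operatorname{Re}\zeta\le\alpha+\frac\pi2+3\phi_0$. Its only poles there are $\zeta_\pm=-\frac\pi2\pm i\tau$, and the fraction in (6) equals $\cot\frac{\zeta-\zeta_+}2\cot\frac{\zeta-\zeta_-}2$.

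Next, $(\log M)'(\zeta)=\frac12\sum_\pm h(\zeta-\alpha\pm i\tau)$, where
$$h(u)=\frac12\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{e^{\nu u}\,d\nu}{\cosh(\pi\nu/2)\sinh\alpha\nu}.$$
Shifting the contour gives $h(u)=\pm\frac{i\pi}{2\alpha}+O(e^{-c|\operatorname{Im}u|})$ for $\pm\operatorname{Im}u\ge0$, in closed substrips of $|\operatorname{Re}u|<\alpha+\frac\pi2$. So in closed substrips of the original strip,
$$|\log M(\zeta)|\le C(1+|\operatorname{Im}\zeta|),\tag{7}$$
and for $\pm\operatorname{Im}\zeta\ge\tau+1$,
$$M(\zeta)=M_\pm e^{\pm i\pi\zeta/(2\alpha)}\big(1+O(e^{-c(|\operatorname{Im}\zeta|-\tau)})\big),\qquad |M_\pm|\le e^{C(1+\tau)}.$$
By (6), the last formula persists in the continued strip.

Let $S=M$ if $\sharp=D$, and $S=M\cos\frac{\pi\zeta}{2\alpha}$ if $\sharp=N$. Recall that $e^\tau\le2/\delta$. At distance at least $\phi_0/2$ from the poles we have $|S|\le\delta^{-C}$. Moreover, for some constants $S_\pm$,
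$$S(\zeta)=S_\pm+O(\delta^{-C}e^{-c|\operatorname{Im}\zeta|})\qquad(\pm\operatorname{Im}\zeta\ge\tau+1).\tag{8}$$

**The solution.** Take $Y\ge\tau+1$ and $b\in[\frac\pi2+\phi_0,\frac\pi2+2\phi_0]$. Let $\mathcal C$ consist of the path
$$b+i\infty\to b+iY\to-b+iY\to-b+i\infty$$
and its oriented image under $\zeta\mapsto-\zeta$. Even functions integrate to zero over $\mathcal C$. Set
$$\Psi(r,\phi)=\frac1{2\pi i}\int_{\mathcal C}e^{kr\cos\zeta}\,S(\phi+\zeta)\,d\zeta .$$
This is independent of $Y$ and $b$. It is a superposition of the functions $e^{kr\cos(\zeta-\phi)}$, so $(\Delta-k^2)\Psi=0$.

After integration by parts, $r^{-1}\partial_\phi$ multiplies the integrand by $k\sin\zeta$. The Robin condition holds because $(1+k\sin\zeta)S(\zeta)$ is even. The wall condition holds because $S(\alpha+\zeta)$ is even for $\sharp=D$ and odd for $\sharp=N$.

**The range $r\le1$.** Take $Y=\tau+1+\log(1/r)$, so that $kre^Y\asymp1$, and insert (8). The constants $S_\pm$ contribute a multiple of the Bessel function $I_0(kr)$. The rest is $O(\delta^{-C}r^c)$, with gradient $O(\delta^{-C}r^{c-1})$. Thus $\Psi$ is bounded and in $H^1$ near the corner, and the corner contributes nothing to Green's formula.

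**The range $r\ge1$.** Deform $\mathcal C$ to the lines $\operatorname{Re}\zeta=\pm b$. Take $b=\frac\pi2+2\phi_0$ if $\phi\le\frac32\phi_0$, and $b=\frac\pi2+\phi_0$ otherwise. The line integrals and their gradients are $O(\delta^{-C}e^{-ckr})$.

In the first case, and only then, we also collect the residues $e^{\pm ips-z}\operatorname{Res}_{\zeta_\pm}S$. By (6),
$$\operatorname{Res}_{\zeta_\pm}M=\pm\frac2{ip}M(\zeta_\pm+2\alpha).$$
The definition of $M$ gives $\arg M(\zeta_\pm+2\alpha)=\pm\vartheta_D$. Hence the residues add up to $A\,e^{-z}\sin(ps+\vartheta_\sharp)$ for some $A>0$. We have $A\ge\delta^C$, by (7) and $|\cos\frac{\pi\zeta_\pm}{2\alpha}|\ge\sinh\frac{\pi\tau}{2\alpha}\ge c\delta$. Since $e^{-z}\le e^{-cr}$ for $\phi_0\le\phi\le2\phi_0$, the function $\Psi_\sharp=\Psi/A$ has the stated properties. ∎

We obtain a *scattering solution* $\Psi^{\rm sc}$ for the cross-section of every ridge.

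* If the second side is a wall, take $\alpha=\theta_e$ and $\Psi^{\rm sc}=-2ie^{i\vartheta_\sharp}\Psi_\sharp$.
* If it is Steklov, take $\alpha=\theta_e/2$. Extend $\Psi_N$ evenly and $\Psi_D$ oddly across the bisector, and put $\Psi^{\rm sc}=-i(e^{i\vartheta_N}\Psi_N+e^{i\vartheta_D}\Psi_D)$.

Up to the errors in Lemma 3,
$$\Psi^{\rm sc}=(e^{-ips}+\mathsf r\,e^{ips})e^{-z}\ \text{ near the first side},\qquad\Psi^{\rm sc}=\mathsf t\,e^{ips}e^{-z}\ \text{ near the second},\tag{9}$$
in the coordinates $(s,z)$ of each side. Here $|\mathsf r|,|\mathsf t|\le1$, and $\mathsf t=0$ for a wall.

## 5. The ridge constant

**Proposition 4.** $\ n\,b_e=\kappa_m(2\pi)^{-m}Z_e$.

*Proof.* Let $A$ be the Dirichlet-to-Neumann operator on $L^2(0,\infty)$ for $-\Delta+1$ in the sector of angle $\alpha$ with wall type $\sharp$. By the trace inequality, $A\ge c>0$. Let $A_0$ be this operator for $\alpha=\pi/2$. By reflection, $A_0=\sqrt{1-\partial_s^2}$ with condition $\sharp$ at $0$. Put $B=A^{-1}$, $B_0=A_0^{-1}$ and $V=B-B_0$.

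**Step 1: $V$ is trace class.** The representation in this step also appears in [P].

With $x=\log r$, the energy is $\iint(|u_\phi|^2+|u_x|^2+e^{2x}|u|^2)\,dx\,d\phi$. The Kontorovich–Lebedev transform has kernel $K_{i\nu}(r)$ and Plancherel measure $2\pi^{-2}\nu\sinh\pi\nu\,d\nu$. It turns $-\partial_x^2+e^{2x}$ into $\nu^2$.

The Neumann-to-Dirichlet map of the remaining angular equation $u''=\nu^2u$ is $t_\alpha(\nu)/\nu$. Here $t_\alpha=\coth\alpha\nu$ for $\sharp=N$, and $t_\alpha=\tanh\alpha\nu$ for $\sharp=D$. By [GR, 6.576.4],
$$\int_0^\infty K_{i\nu}K_{i\mu}\,dr=\frac{\pi^2}{2(\cosh\pi\nu+\cosh\pi\mu)}.$$
So the unit vectors $k_\nu=K_{i\nu}/\|K_{i\nu}\|$ satisfy $\|k_\nu-k_\mu\|\le C|\nu-\mu|$, and
$$V=\int_0^\infty v(\nu)\,\langle\cdot,k_\nu\rangle k_\nu\,d\nu,\qquad v(\nu)=\tfrac12\tanh\pi\nu\,\big(t_\alpha(\nu)-t_{\pi/2}(\nu)\big).\tag{10}$$
The function $v$ is bounded, has constant sign and decays exponentially. So $V$ is trace class and semidefinite. Formula (10) is analytic in trace norm for $\operatorname{Re}\alpha>0$.

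Write $|V|=Q^*Q$ with $Qf(\nu)=|v(\nu)|^{1/2}\langle f,k_\nu\rangle$. Approximate $k_\nu$ by a step function with $j$ equal steps on $[0,C\log j]$, and by zero beyond. This bounds the singular values: $s_{j+1}(Q)\le Cj^{-1}\log j$ for $j\ge2$. Hence $\sum_j s_j(V)^{3/4}<\infty$.

**Step 2: $b_e$ as a trace.** Let $f(\lambda)=(1+\lambda)^{-n-1}$. For $k>0$, the operator
$$(1+kA)^{-1}-(1+kA_0)^{-1}=k(B+k)^{-1}V(B_0+k)^{-1}$$
has singular values at most $\min(1,s_j(V)/k)$. Telescoping the powers gives
$$\|f(kA)-f(kA_0)\|_1\le Ck^{-3/4}(1+k)^{-n}.\tag{11}$$

Suppose first that the second side of $e$ is a wall, so that $\alpha=\theta_e$. Integrate the difference of the diagonals of $f(D_e)$ and $f(D_F)$ against $\chi(s/L)^2\,ds$. We compute the result in two ways.

First, $f(D_e)=\int_0^\infty f''(\lambda)(\lambda-D_e)_+\,d\lambda$. So the result is
$$\int_0^\infty f''(\lambda)\lambda^nG_e(\lambda L)\,d\lambda\ \xrightarrow[L\to\infty]{}\ nm\,b_e\int_0^\infty f(\lambda)\lambda^{m-1}d\lambda .$$

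Second, Fourier transformation along the ridge and dilation identify $D_e$ with $\int^\oplus|\eta|A\,d\eta$. So the result is also
$$\frac{m\kappa_m}{(2\pi)^m}\int_0^\infty\Big\{\operatorname{tr}\Big[\chi\big(\tfrac s{Lk}\big)^2\big(f(kA)-f(kA_0)\big)\Big]\pm\int_0^\infty\chi\big(\tfrac s{Lk}\big)^2P_k(2s)\,ds\Big\}k^{m-1}dk .$$
The sign is $+$ for N and $-$ for D. The function $P_k$ is the convolution kernel of $f(k\sqrt{1-\partial_s^2})$ on $\mathbb R$. It is even, has mass $f(k)$, and is nonnegative because $f$ is completely monotone.

By (11), dominated convergence applies as $L\to\infty$. Comparing the two limits, and recalling that $Z_\sharp(\pi/2)=\pm\frac14$, we get
$$n\,b_e=\kappa_m(2\pi)^{-m}\big(\operatorname{tr}(B^m-B_0^m)+Z_\sharp(\pi/2)\big).$$
If both sides are Steklov, splitting into even and odd functions gives the sum of the N and D expressions with $\alpha=\theta_e/2$. It remains to prove
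$$\operatorname{tr}(B^m-B_0^m)=Z_\sharp(\alpha)-Z_\sharp(\pi/2)\qquad\text{for every }m\ge1.\tag{12}$$
For $m=1$ this follows from (10), (1) and $\tanh x=2\coth 2x-\coth x$.

**Step 3: all $m$.** Both sides of (12) are analytic in $\alpha$. So we may assume that $\alpha$ is slightly larger than $\pi/2$.

We use the theorems of Krein and Birman–Krein [Y, Ch. 8]. For trace class $V$ there is a real $\xi\in L^1(\mathbb R)$ such that:

* $\operatorname{tr}(B^m-B_0^m)=\int mx^{m-1}\xi(x)\,dx$ for all $m\ge1$;
* $\xi\ge0$ if $V\ge0$, and $\xi\le0$ if $V\le0$;
* the determinant of the scattering matrix is $e^{-2\pi i\xi(x)}$ for a.e. $x$ in the absolutely continuous spectrum.

The spectrum of $B_0$ is simple, and we parametrise it by $x=\operatorname{sech}\tau\in(0,1)$. Let $\varsigma=\vartheta_D$ for $\sharp=D$, and $\varsigma=\vartheta_N-\frac\pi2$ for $\sharp=N$.

Let $u_\tau$ be the trace of $\Psi_\sharp(X\cosh\tau)$ on the Steklov side. It equals $\sin(s\sinh\tau+\vartheta_\sharp)$ plus an $L^2$ remainder. For $g\in C_c^\infty(0,\infty)$, the superposition of these solutions with weight $g$ lies in $H^1$ of the sector. Hence $B\int gu_\tau\,d\tau=\int g\operatorname{sech}\tau\,u_\tau\,d\tau$, and
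$$e^{-itB}\int gu_\tau\,d\tau=\int g\,e^{-it\operatorname{sech}\tau}u_\tau\,d\tau .$$
As $|t|\to\infty$, the contribution of the remainders tends to zero by the Riemann–Lebesgue lemma. By nonstationary phase, only the component $e^{is\sinh\tau}$ survives on $s>0$ as $t\to-\infty$, and only $e^{-is\sinh\tau}$ survives as $t\to+\infty$. So the scattering matrix is $e^{-2i\varsigma}$.

Put $\xi_*=\varsigma/\pi$ on $(0,1)$ and $\xi_*=0$ elsewhere. We have shown that $\xi-\xi_*$ is integer-valued on $(0,1)$.

For $\alpha>\pi/2$,
$$\vartheta_N-\vartheta_D=\arctan\Big(\tan\frac{\pi^2}{4\alpha}\tanh\frac{\pi\tau}{2\alpha}\Big)=\int_0^\infty\frac{\sinh\pi\nu}{\sinh2\alpha\nu}\,\frac{\sin2\nu\tau}\nu\,d\nu .$$
To check the last equality, differentiate in $\tau$ and use [GR, 3.981.5]. Integration by parts gives $\int_0^1\sin(2\nu\tau)\,d(x^m)=2\pi\nu\gamma_m(\nu)$. Therefore
$$\int mx^{m-1}\xi_*\,dx=Z_\sharp(\alpha)-Z_\sharp(\pi/2)\qquad\text{for all }m\ge1.\tag{13}$$

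As $\alpha\to\pi/2$, the total variation of $1-\tanh(\pi\nu/2)\coth\alpha\nu$ tends to zero, so $\vartheta_D\to0$ uniformly in $\tau$. Thus $|\xi_*|<1$ for our $\alpha$. It follows that $\xi-\xi_*$, like $\xi$, is everywhere nonnegative or everywhere nonpositive. Its integral is zero, by (12) and (13) for $m=1$. So $\xi=\xi_*$, and (13) proves (12). ∎

## 6. A lower bound for the density of eigenvalues

Fix an even Schwartz function $\rho\ge0$ with $\int\rho=1$, $\rho(0)>0$ and $\operatorname{supp}\hat\rho\subset[-1,1]$. Put $\rho_T(u)=T\rho(Tu)$ and $C_\Gamma=\kappa_n|\Gamma|/(2\pi)^n$.

**Proposition 5.** *There are $\varepsilon,c_0>0$ such that, for large $\Lambda$, $T=c_0\log\Lambda$ and $\Lambda/2\le\lambda\le2\Lambda$,*
$$\sum_j\rho_T(\lambda-\sigma_j)\ge nC_\Gamma\lambda^{n-1}-C\Lambda^{n-1-\varepsilon}.$$

### 6.1. Rays

A *ray* moves in a straight line with unit speed in a Steklov facet. A *collision* is a transversal hit of the interior of a ridge. The ray then either reflects or passes into the adjacent facet, if that facet is Steklov. In both cases the component of velocity along the ridge is preserved.

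The next lemma is a branching version of Sinai's bound for billiards in a polyhedral angle [S].

**Lemma 6.** *A ray has at most $C(1+T)$ collisions in time $T$.*

*Proof.* By compactness, in a sufficiently short time a ray meets only ridges that have a common point. So consider a family $\mathcal L$ of ridge planes with nonempty intersection $P$. It suffices to bound the total number of collisions of a ray that collides only with planes of $\mathcal L$. We use induction on $|\mathcal L|$, the empty family being trivial.

Place the origin in $P$. Let $x^\perp,v^\perp$ be the components of position and velocity orthogonal to $P$. The velocity jump at a collision is orthogonal to $P$ and to $x^\perp$. So $|v^\perp|$ and $x^\perp\cdot v^\perp$ are continuous, and
$$|x^\perp|^2=a^2+b^2(t-t_0)^2,\qquad a\ge0,\quad b=|v^\perp|.$$
If there is any collision, then $b>0$.

If $a=0$, then $v^\perp$ is parallel to $x^\perp$, and transversality permits a collision only at $t_0$.

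If $a>0$, the curve $x^\perp/|x^\perp|$ has speed $ab/|x^\perp|^2$, so its length is at most $\pi$. Cut it into a bounded number of short arcs. By compactness, the planes met by a sufficiently short arc share a unit vector orthogonal to $P$. They therefore form a proper subfamily of $\mathcal L$, and the induction hypothesis applies to each arc. ∎

Let $\varepsilon\in(0,\frac1{200}]$, to be fixed below, and put
$$\delta=\Lambda^{-2\varepsilon},\qquad w=\delta^3,\qquad \ell=\delta^{-2}\Lambda^{-1}.$$

Consider a ray starting at $x\in F$ in direction $\omega$. After a given sequence of collisions it has the form $\iota(x+t\omega)$ in a facet $F'$. Here $\iota$ is an isometry between the hyperplanes of $F$ and $F'$, obtained by unfolding. It depends only on the sequence of ridges and facets.

By Lemma 6, at most $Ce^{CT}$ pairs $(\iota,F')$ occur up to time $T+1$. Choose $c_0=c_0(\varepsilon)$ so that this number is at most $C\delta^{-1/2}$.

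Call $(x,\omega)$ *good* if $d_F(x)\ge\delta$ and the following hold for all these pairs.

1. The line $\iota(x+\mathbb R\omega)$ stays at distance at least $\delta$ from the $(n-2)$-faces of $F'$.
2. The components of its direction tangent and normal to each ridge of $F'$ have length at least $\delta$.
3. If $F'=F$, then $|\iota(x+t\omega)-x|>2w$ for all $t\ge\delta/2$.

For one pair, each condition fails on a set of measure $O(\delta)$. For condition 1, fix $\omega$; then $x$ must lie within $\delta$ of one of finitely many hyperplanes. Condition 2 is clear. For condition 3, fix $x$; then $\omega$ must lie within $Cw/\delta$ of the direction of $\iota^{-1}x-x$. Hence the data that are not good have measure $O(\delta^{1/2})$.

### 6.2. Good wave packets do not return

Fix a real radial $g\in C_c^\infty(B(0,1))$ on $\mathbb R^n$ with $\|g\|_2=1$, and let $g_w=w^{-n/2}g(\cdot/w)$. On $F$ put
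$$\Phi(x')=g_w(x'-x)\,e^{i\mu\omega\cdot(x'-x)}.$$

**Lemma 7.** *If $\varepsilon$ is small enough, then for good $(x,\omega)$, $\Lambda/4\le\mu\le4\Lambda$ and $|t|\le T$,*
$$\langle e^{-itD}\Phi,\Phi\rangle=e^{-it\mu}\int g_w(x'-t\omega)g_w(x')\,dx'+O(\Lambda^{-1/4}).$$

*Proof.* By conjugation we may take $t\ge0$. We write $\lesssim$ for an inequality up to a factor $\delta^{-C}$, with $C$ independent of $\varepsilon$. Thus $\ell\lesssim\Lambda^{-1}$ and $T\lesssim1$.

**Beams.** The rays from $(x,\omega)$ up to time $T+1$ form a tree with $\lesssim1$ segments. Each segment $\beta$ lies on a chord $x_\beta(t)=\iota_\beta(x+t\omega)$ of a facet $F_\beta$, with direction $\omega_\beta$.

Suppose that the ball $B(x_\beta(t),2w)$ meets a ridge of $F_\beta$. By conditions 1 and 2, the line crosses that ridge within time $2w/\delta$ of $t$. This crossing is an end of the chord, and it lies at distance at least $c\delta$ from all other ridges. So the ball meets $\partial F_\beta$ only near the ends of the chord, and only one ridge at a time.

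At a collision, let $k$ and $p$ be the lengths of the tangential and normal components of the incoming direction. Both are at least $\delta$. They determine $\Psi^{\rm sc}$, $\mathsf r$ and $\mathsf t$ in (9).

Give the first segment the amplitude $a_\beta=1$. At each collision, multiply the amplitude by $\mathsf r$ for the reflected segment and by $\mathsf t$ for the transmitted one. Then $|a_\beta|\le1$. Put
$$g_\beta=g_w(\iota_\beta^{-1}x'-x-t\omega),\qquad \psi_\beta=\omega\cdot(\iota_\beta^{-1}x'-x)-t,$$
$$U_\beta=a_\beta\,\chi\Big(\frac{2z}{c_1\ell}\Big)\big(g_\beta+iz\,\omega_\beta\cdot\nabla g_\beta\big)e^{i\mu\psi_\beta-\mu z}\qquad(x'\in F_\beta,\ z\ge0),$$
and $U_\beta=0$ elsewhere. Direct computation gives, for $x'$ inside $F_\beta$,
$$(i\partial_t-\partial_{\mathbf n})U_\beta=0\ \text{ at }z=0,\qquad |\Delta U_\beta|\lesssim1.\tag{14}$$
Indeed, the terms of order $\mu$ in $\Delta U_\beta$ cancel, except for one multiplied by $z$. Derivatives of the cutoff contribute $O(\Lambda^{-\infty})$, because $\mu\ell\ge\delta^{-2}/4$.

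**Gluing at the ridges.** The segments meeting at a collision $v$ have the same functions $g_\beta$ and $\psi_\beta$ on the ridge. With $\beta$ the incoming segment, set
$$U_v=a_\beta\,g_\beta(t,y)\,e^{i\mu\psi_\beta(t,y)}\,\Psi^{\rm sc}(\mu X).$$
By (5) and Lemma 3, $U_v$ satisfies the wall condition, if there is one, and
$$|\Delta U_v|\lesssim\Lambda,\qquad |(i\partial_t-\partial_{\mathbf n})U_v|\lesssim1\ \text{ on the Steklov sides}.\tag{15}$$
On $\ell\le|X|\le2\ell$, compare $U_v$ with the sum of the beams meeting at $v$. By (9), Lemma 3 and Taylor's formula for $g_\beta$, the difference is $\lesssim\Lambda^{-1}$ and its gradient is $\lesssim1$.

Define
$$U=\Big(1-\chi\big(\operatorname{dist}(\cdot,K)/\ell\big)\Big)\sum_\beta U_\beta+\sum_v\chi(|X|/\ell)\,U_v .$$
Each term is supported in a collar or tube of Section 3. Wherever the first cutoff varies on these supports, $\operatorname{dist}(\cdot,K)=|X|$. The function $|X|$ has zero normal derivative on the sides of the wedge. So $U(t)$ is admissible, is smooth in $t$, and satisfies the wall conditions.

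By (14), (15) and the comparison above:

* $|\Delta U|\lesssim\Lambda$ within distance $2\ell$ of $K$, and $|\Delta U|\lesssim1$ elsewhere;
* on $\Gamma$, $(i\partial_t-\partial_{\mathbf n})U$ is $\lesssim1$ and is supported within distance $2\ell$ of $K$.

The $2\ell$-neighbourhood of $K$ has volume $O(\ell^2)$ and meets $\Gamma$ in area $O(\ell)$. Consequently
$$\|\Delta U\|_{L^2(\Omega)}\lesssim1,\qquad\|(i\partial_t-\partial_{\mathbf n})U\|_{L^2(\Gamma)}\lesssim\Lambda^{-1/2}.\tag{16}$$
Also $U(0)|_\Gamma=\Phi$, so $q[\Phi]\le\|\nabla U(0)\|^2\lesssim\Lambda$.

**Comparison with the true evolution.** Fix $t_0\in[0,T]$ and let $h(t)=e^{-i(t-t_0)D}\Phi$. By (2) and Green's formula,
$$\frac d{dt}\langle U,h\rangle_\Gamma=-i\big\langle(i\partial_t-\partial_{\mathbf n})U,h\big\rangle_\Gamma-i\langle\Delta U,Eh\rangle_\Omega .$$
The Friedrichs inequality on normal segments of length $O(\ell)$, and on sectors of radius $2\ell$, gives
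$$\|Eh\|^2_{L^2(\operatorname{supp}U)}\lesssim\ell\|h\|^2+\ell^2q[h]\lesssim\Lambda^{-1}.$$
Using (16) and integrating over $[0,t_0]$, we obtain
$$|\langle U(t_0),\Phi\rangle-\langle e^{-it_0D}\Phi,\Phi\rangle|\lesssim\Lambda^{-1/2}.$$
Fix $\varepsilon$ so small that this error is $O(\Lambda^{-1/4})$.

The ridge terms vanish on $\operatorname{supp}\Phi$. Every beam except the first vanishes for $t<\delta/2$, and misses $\operatorname{supp}\Phi$ afterwards by condition 3. So only the first beam contributes to $\langle U(t_0),\Phi\rangle$, and it gives the stated main term. ∎

### 6.3. Proof of Proposition 5

By Plancherel's theorem, for every $f\in L^2(\Gamma)$,
$$(2\pi)^{-n}\int_{\rm good}\int_0^\infty|\langle f,\Phi\rangle|^2\mu^{n-1}\,d\mu\,dx\,d\omega\le\|f\|^2.$$
Since $\rho\ge0$, it follows that
$$\operatorname{tr}\rho_T(\lambda-D)\ge(2\pi)^{-n}\int_{\rm good}\int_{|\mu-\lambda|\le w^{-2}}\langle\rho_T(\lambda-D)\Phi,\Phi\rangle\,\mu^{n-1}\,d\mu\,dx\,d\omega .$$

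The integral in Lemma 7 is the Fourier transform of a probability density $k_w(u)=wk_1(wu)$, where $k_1$ is a fixed Schwartz function. Therefore
$$\langle\rho_T(\lambda-D)\Phi,\Phi\rangle=(\rho_T*k_w)(\lambda-\mu)+O(T\Lambda^{-1/4}).$$
The mass of $\rho_T*k_w$ outside $[-w^{-2},w^{-2}]$ is $O(w)$. Hence the trace is at least
$$nC_\Gamma\lambda^{n-1}\big(1-C\delta^{1/2}-CTw^{-2}\Lambda^{-1/4}\big).$$
Here $\delta^{1/2}=\Lambda^{-\varepsilon}$ and $w^{-2}=\Lambda^{12\varepsilon}$, with $\varepsilon\le\frac1{200}$. The proposition follows. ∎

## 7. Proof of the Theorem

Let $P(\lambda)$ be the sum of the two main terms in the Theorem for $\lambda\ge0$, and $P(\lambda)=0$ for $\lambda<0$. Propositions 2 and 4 give
$$\int_0^\lambda(N-P)=O(\lambda^{n-1}\log^2\lambda).$$

Fix a large $\Lambda$, let $T=c_0\log\Lambda$, and put $H=\rho_T*(N-P)$. The integral of $H$ over any subinterval of $[\Lambda/2,2\Lambda]$ is $O(\Lambda^{n-1}\log^2\Lambda)$. By Proposition 5, $H'\ge-C\Lambda^{n-1-\varepsilon}$ on that interval.

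Let $h=\Lambda^{\varepsilon/2}$ and $\lambda\in[\frac23\Lambda,\frac32\Lambda]$. Then
$$\frac1h\int_{\lambda-h}^\lambda H-Ch\Lambda^{n-1-\varepsilon}\le H(\lambda)\le\frac1h\int_\lambda^{\lambda+h}H+Ch\Lambda^{n-1-\varepsilon}.$$
Since $\rho$ is even, $\rho_T*P=P+O(\Lambda^{n-2})$ on this interval. Hence
$$(\rho_T*N)(\lambda)=P(\lambda)+O(\Lambda^{n-1-\varepsilon/3}).\tag{17}$$

It remains to remove the smoothing. Each eigenvalue within $1/T$ of $\lambda$ contributes at least $\int_0^1\rho>0$ to the increment of $\rho_T*N$ over $[\lambda-1/T,\lambda+1/T]$. All other contributions are nonnegative. So (17) shows that this interval contains $O(\Lambda^{n-1}/T)$ eigenvalues whenever $|\lambda-\Lambda|\le\Lambda/4$. Therefore
$$|N(\Lambda-u)-N(\Lambda)|\le C(|u|+1/T)\Lambda^{n-1}\qquad(|u|\le\Lambda/4).$$
Integrate against $\rho_T(u)\,du$. The range $|u|>\Lambda/4$ is negligible, by Lemma 1. We obtain
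$$|(\rho_T*N)(\Lambda)-N(\Lambda)|\le C\Lambda^{n-1}/T.$$
Together with (17), this gives $N(\Lambda)=P(\Lambda)+O(\Lambda^{n-1}/\log\Lambda)$. ∎

## 8. Cuboids and the sloshing conjecture

For right angles, the coefficient $\kappa_m(2\pi)^{-m}Z_S(\pi/2)$ equals $\frac1{2\pi}$ when $d=3$, and $\frac1{8\pi}+\frac1{2\pi^2}$ when $d=4$. Both values agree with [GLPS].

Now consider the triangular prism of [MSS]. Its free surface is an $L\times M$ rectangle. The walls along the sides of length $L$ are vertical, and the other two walls make angles $\alpha$ and $\beta$ with the surface. By (1), the Theorem gives the following.

**Corollary.** *For all $\alpha,\beta>0$ with $\alpha+\beta<\pi$, the sloshing eigenvalues satisfy*
$$N(\sigma)=\frac{LM}{4\pi}\sigma^2+\frac{L+M\,(I(\alpha)+I(\beta))}{2\pi}\,\sigma+O(\sigma/\log\sigma).$$

The counting-function conjecture of [MSS] concerns angles $\alpha=\pi/(2q)$, and likewise for $\beta$. It asserts this formula with remainder $o(\sigma)$ and with $I(\alpha)/2$ replaced by
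$$Y=-\frac14+\frac12\mathbf 1_{q\text{ odd}}+\sum_{\substack{0<j<q\\ j\text{ odd}}}\csc j\alpha-\frac1\pi\sum_{j=1}^{q-1}\int_0^1\arctan\big(\sqrt{1-t^2}\cot j\alpha\big)\,dt .$$
The last integral equals $\frac\pi2(\sec j\alpha-\tan j\alpha)$. Pairing $j$ with $q-j$ exchanges $\sec$ with $\csc$ and $\tan$ with $\cot$. It also gives
$$\frac12\sum_{j=1}^{q-1}\cot j\alpha=\sum_{\substack{0<j<q\\ j\text{ even}}}\csc j\alpha+\frac12\mathbf 1_{q\text{ even}} .$$
Thus $Y=\frac14+\frac12\sum_{j=1}^{q-1}\csc j\alpha$. On the other hand,
$$I(\alpha)=\int_0^\infty\frac{1+2\sum_{j=1}^{q-1}\cosh2j\alpha\nu}{\cosh\pi\nu}\,d\nu=\frac12+\sum_{j=1}^{q-1}\sec j\alpha=2Y.$$
This proves that conjecture. Their stronger conjecture on the asymptotic completeness of individual quasi-eigenvalues is not addressed here.
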